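\documentclass[11pt,letterpaper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{booktabs,array,tabularx}
\usepackage{microtype}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[font=small,labelfont=bf]{caption}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\newcommand{\Prb}{\mathbb P}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\Rev}{\mathrm{Rev}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\cl}{span}
\DeclareMathOperator{\Var}{Var}

\title{Efficiency of First-Price Auctions with Matroid Constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
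\maketitle

\begin{abstract}
First-price auctions often allocate many resources at once. We study their equilibrium welfare when values are independent and the feasible sets of winners form a matroid. For one item, the worst-case efficiency is exactly $1-1/e^2\approx0.865$. For general matroids, the best known guarantee has been the smoothness bound $1-1/e\approx0.632$. We show that neither constant is the answer for matroids. On every matroid, every Bayes--Nash equilibrium obtains at least $0.72$ of the optimal welfare. Conversely, we construct matching markets with exact equilibria whose efficiency tends to $3/4$. The price of anarchy for matroids therefore lies between $0.72$ and $0.75$.
\end{abstract}

\section{Introduction}

Many markets accept the highest feasible combination of bids and charge each winner the amount offered. This rule is easy to run, but it encourages bidders to offer less than their values. Bidders who face different competition shade by different amounts, so the highest bids need not come from the highest values~\cite{vickrey1961}. The \emph{price of anarchy} measures the resulting loss: it is the smallest share of optimal expected welfare that an equilibrium can deliver~\cite{rst2017}.

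Consider a seller who can serve any independent set of a matroid. This model includes the sale of identical units, the assignment of items to bidders who each accept only some of them, and the selection of links in a spanning tree~\cite{bikhchandani2011}. Each bidder has a private value for being served, and the values are drawn independently from possibly different distributions. The smoothness method guarantees a $1-1/e$ share of optimal welfare on every matroid~\cite{st2013,hht2014}. For a single item, independence raises the guarantee to the tight value $1-1/e^2$~\cite{jinlu2023}. To our knowledge, neither end of this interval had been ruled out for matroids. Does independence improve on smoothness for all matroids? And is a single item the worst case?

The difficulty is that rivals in a matroid need not face the same competition. With one item, all bidders respond to one distribution of the winning bid. A bidder who shades heavily must therefore lose to rivals who also shade, and these rivals have values well above their bids. In a matroid, one bid can displace another through a chain of exchanges. The bidder at one end of the chain may face a highly uncertain price, while the bidder at the other end faces a known price and bids her full value.

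\subsection{Results and approach}

We answer both questions: independence helps on every matroid, and a single item is not the worst case. Table~\ref{tab:results} lists the bounds. They do not determine the exact constant, but they reduce the width of the possible range from about $0.23$ to $0.03$.

\begin{table}[t]
\centering
\caption{Equilibrium efficiency of first-price auctions with independent values.}
\label{tab:results}
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabularx}{\textwidth}{@{}>{\raggedright\arraybackslash}Xll@{}}
\toprule
\textbf{Bound} & \textbf{Previously known} & \textbf{This paper}\\
\midrule
Guarantee for every matroid & $1-1/e\approx0.632$~\cite{hht2014} & $0.72$ (Theorem~\ref{thm:guarantee})\\
Worst known matroid instances & $1-1/e^2\approx0.865$~\cite{jinlu2023} & $3/4$ (Theorem~\ref{thm:instance})\\
\bottomrule
\end{tabularx}
\end{table}

We first prove that every equilibrium on every matroid has efficiency at least $0.72$ (Theorem~\ref{thm:guarantee}). The result allows atoms, mixed strategies, overbidding, and arbitrary tie-breaking. A bidder accepts a substantial risk of losing only when the bid she needs is uncertain. With independent bids, this uncertainty must come from rivals whose individual bids matter. The matroid limits their influence: raising one bid removes at most one element from a greedy basis. A variance inequality then bounds the total uncertainty by the probabilities that high bidders would still win with lower bids. In equilibrium these probabilities are controlled by the bidders' utilities, which count toward welfare.

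We then construct transversal matroids on which the efficiency tends to $3/4$ (Theorem~\ref{thm:instance}). The construction assigns two tasks to different bidders. Flexible bidders, who appear at random, create the uncertainty that leads high-value specialists to bid zero. Other bidders, who compete at a known price, receive the capacity that the specialists lose. The flexible bidders are served in the optimal allocation too, so their surplus does not make up for the loss.

\subsection{Related work}

Welfare bounds for greedy auctions were developed in~\cite{lucier2010}, and the smoothness framework for mechanisms in~\cite{st2013}. Hartline, Hoy, and Taggart~\cite{hht2014} separate the analysis into a best-response inequality and a comparison between revenue and critical bids; their framework gives $1-1/e$ for first-price matroid auctions. We keep this division and add an inequality that uses independence. The constant $1-1/e$ is tight for one item with correlated values~\cite{syrgkanis2014}, and for simultaneous first-price auctions with submodular bidders~\cite{ckst2016}.

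For one item with independent values, Hoy, Taggart, and Wang~\cite{htw2018} first passed this barrier, obtaining $0.743$. The idea of counting the surplus of the rivals who outbid an efficient bidder is theirs. Jin and Lu~\cite{jinlu2023} established the tight bound $1-1/e^2$, and a shorter proof appears in~\cite{short2026}. Hartline, Shah, and vonAllmen~\cite{hsv2026} study large supplies of identical units and trace inefficiency to uncertainty in the critical bid. Our guarantee requires no assumption on the supply or on the matroid.

The variance bound we use is a standard refinement of the Efron--Stein inequality~\cite{efron1981}, obtained from the biased Fourier expansion~\cite[Chapter~8]{odonnell2014}. Influences of the event that a random set spans an element also play a central role in the analysis of erasure codes~\cite{kudekar2017}.

\medskip
\noindent\textbf{Organization.}\enspace
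Section~\ref{sec:model} defines the auction. Section~\ref{sec:guarantee} proves the welfare guarantee, and Section~\ref{sec:instance} constructs the inefficient equilibria. Section~\ref{sec:conclusion} states what remains open. Standard facts and numerical estimates are proved in the appendices.

\section{Model and benchmarks}
\label{sec:model}

The bidders $[n]=\{1,\ldots,n\}$ form the ground set of a matroid with rank function $r$. A set $S$ \emph{spans} bidder $i$, written $i\in\cl(S)$, if $r(S\cup\{i\})=r(S)$. Bidder $i$ has a nonnegative value $v_i$ with finite mean. The values are independent. Each bidder chooses a bid $b_i\ge0$ using her value and private randomness, so the pairs $(v_i,b_i)$ are independent as well.

The seller selects an independent set of maximum total bid, and each selected bidder pays her bid. Ties may be resolved by any measurable, possibly randomized, rule that depends only on the bids. Let $a_i(b)$ be the probability that $i$ wins with bid $b$ against the other bidders' strategies, and write $u_i=(v_i-b_i)a_i(b_i)$ for her interim utility. The strategies form a \emph{Bayes--Nash equilibrium} if, for every $i$, almost surely
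\[
u_i\ge(v_i-b)a_i(b)\qquad\text{for all }b\ge0.
\]
In particular, $u_i\ge0$. Expected revenue and welfare are
\[
\Rev=\sum_i\E[b_ia_i(b_i)],\qquad
\SW=\sum_i\E[v_ia_i(b_i)]=\Rev+\sum_i\E[u_i].
\]
The benchmark $\OPT$ is the expected maximum total value of an independent set. The \emph{efficiency} of an equilibrium is $\SW/\OPT$. The price of anarchy for matroids is its infimum over all matroids, distributions with $\OPT>0$, tie-breaking rules, and equilibria.

Both revenue and optimal welfare are areas under rank curves. For a level $t\ge0$, let $S_t=\{k:b_k>t\}$ and $V_t=\{k:v_k>t\}$. The greedy algorithm gives
\begin{equation}
\Rev=\int_0^\infty\E[r(S_t)]\,dt,\qquad
\OPT=\int_0^\infty\E[r(V_t)]\,dt.
\label{eq:areas}
\end{equation}
The competition facing bidder $i$ is described by
\[
x_i(t)=\Prb\bigl[i\notin\cl(S_t\setminus\{i\})\bigr].
\]
This is the distribution function of her critical bid. Equilibrium limits how quickly it can rise.

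\begin{lemma}[Best-response bound]
\label{lem:response}
Every bid $b>t$ satisfies $a_i(b)\ge x_i(t)$. In equilibrium, almost surely $(v_i-t)x_i(t)\le u_i$ for all $t\ge0$.
\end{lemma}

The second statement compares the equilibrium bid with a bid just above $t$. Appendix~\ref{app:model} proves the lemma and~\eqref{eq:areas}.

\section{A welfare guarantee for all matroids}
\label{sec:guarantee}

The best-response bound leads to the guarantee $1-1/e$. Our first result improves this constant by showing that the critical-bid distributions of different bidders constrain one another.

\begin{theorem}[Efficiency on every matroid]
\label{thm:guarantee}
For every matroid and all independent nonnegative values with finite means, every Bayes--Nash equilibrium of the first-price auction satisfies $\SW\ge0.72\,\OPT$.
\end{theorem}

To see what must be excluded, consider a bidder of value $1$ whose critical bid has distribution function $1/(e(1-t))$ on $[0,1-1/e]$. Bidding zero is optimal and yields utility $1/e$. If she always loses to a rival whose value equals the critical bid, total welfare is $1-1/e$. This outcome combines a very uncertain critical bid with rivals who earn nothing. We show that independent bidders cannot produce both features.

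\subsection{The gap between optimal welfare and revenue}

Order the bidders by value: write $k\succ i$ if $v_k>v_i$, or if $v_k=v_i$ and $k<i$. The bidders not spanned by their predecessors form an optimal set. Let $w_i(v)$ be the probability that $i$ belongs to this set when her value is $v$. Then
\begin{equation}
\OPT=\sum_i\E[v_iw_i(v_i)].
\label{eq:opt}
\end{equation}

At level $t$, contract the bidders in $S_t$ and select greedily from $V_t$. The result is
\[
I_t=\bigl\{i\in V_t:\ i\notin\cl\bigl(S_t\cup\{k:k\succ i\}\bigr)\bigr\}.
\]
Its members have values above $t$ and bids at most $t$. Since $V_t$ is an initial segment of the order, the rank increments telescope:
\begin{equation}
|I_t|=r(V_t\cup S_t)-r(S_t)\ge r(V_t)-r(S_t).
\label{eq:size}
\end{equation}

Let $z_i(v,t)$ be the probability that $i$ is not spanned by $(S_t\setminus\{i\})\cup\{k:k\succ i\}$ when her value is $v$. Independence gives
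\begin{equation}
\Prb[i\in I_t\mid v_i,b_i]=\one\{b_i\le t<v_i\}\,z_i(v_i,t),
\qquad z_i(v,t)\le\min\{x_i(t),w_i(v)\}.
\label{eq:z}
\end{equation}
Throughout, an integral from $b$ to $v$ is zero when $b\ge v$. Combining~\eqref{eq:areas}, \eqref{eq:size}, and~\eqref{eq:z} yields
\begin{equation}
\OPT-\Rev\le\sum_i\E\int_{b_i}^{v_i}z_i(v_i,t)\,dt.
\label{eq:gap}
\end{equation}

\subsection{Uncertain prices and pivotal bids}

A member $i$ of $I_t$ is not spanned by the realized bids above $t$. Against a fresh draw of the other bids, she would be spanned with probability $1-x_i(t)$. The next proposition bounds the sum of these probabilities.

\begin{proposition}[Uncertainty requires pivotal bids]
\label{prop:pivotal}
For independent pairs $(v_i,b_i)$ and every $t\ge0$,
\begin{equation}
\sum_i\Prb[i\in I_t]\,\bigl(1-x_i(t)\bigr)
\le\sum_k\Prb[b_k>t]\,\frac{x_k(t)+x_k(t)^2}{2}.
\label{eq:pivotal}
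\end{equation}
\end{proposition}

The right side is large only if bidders who bid above $t$ could often win by bidding just above $t$. The proof uses the following variance bound, derived in Appendix~\ref{app:variance}.

\begin{lemma}[Variance and influences]
\label{lem:variance}
Let $S\subseteq[n]$ contain each $k$ independently with probability $p_k$, and let $g$ be a $\{0,1\}$-valued set function. Put $d_k=\Prb[g(S\setminus\{k\})\ne g(S\cup\{k\})]$. Then
\[
\Var(g(S))\le\frac12\sum_kp_k(d_k+d_k^2).
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:pivotal}]
Fix $t$, and abbreviate $x_k=x_k(t)$ and $p_k=\Prb[b_k>t]$. We first separate the randomness of $S_t$ from the order of the remaining bidders. Draw a set $S$ containing each $k$ independently with probability $p_k$. Independently, draw $v_k^0$ from the law of $v_k$ given $b_k\le t$, and $v_k^1$ from its law given $b_k>t$; use zero if the conditioning event is null. Setting $v_k=v_k^1$ on $S$ and $v_k=v_k^0$ elsewhere reproduces the joint law of $S_t$ and the values.

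Let $\succ^0$ be the order defined by $v^0$, and let $L=\{k:v_k^0>t\}$. Define
\[
g_i(S)=\one\bigl\{i\in L,\ i\notin\cl\bigl(S\cup\{k:k\succ^0i\}\bigr)\bigr\}.
\]
Then $g_i(S)=\one\{i\in I_t\}$. Indeed, both sides vanish for $i\in S$. For $i\notin S$, we have $v_i=v_i^0$, and her predecessors in the two orders can differ only within $S$.

Condition on $v^0$, which does not change the law of $S$. Each $g_i$ is nonincreasing in $S$, and $\sum_ig_i(S)=r(S\cup L)-r(S)$. For every set $T$ and every $k\notin T$, it follows that
\begin{align*}
\sum_i\bigl(g_i(T)-g_i(T\cup\{k\})\bigr)
&=\bigl[r(T\cup\{k\})-r(T)\bigr]-\bigl[r(T\cup L\cup\{k\})-r(T\cup L)\bigr]\\
&\le\one\{k\notin\cl(T)\}.
\end{align*}
Let $d_{ik}=\Prb[g_i(S\setminus\{k\})\ne g_i(S\cup\{k\})]$. Each summand on the left is $0$ or $1$. Taking $T=S\setminus\{k\}$ and averaging therefore gives
\[
\sum_id_{ik}\le x_k,\qquad\text{and hence}\qquad\sum_id_{ik}^2\le x_k^2.
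\]

Write $\mu_i=\E[g_i(S)]$, still conditional on $v^0$. Since $g_i(S)=1$ implies $i\notin\cl(S\setminus\{i\})$, we have $\mu_i\le x_i$. Lemma~\ref{lem:variance} now gives
\[
\sum_i\mu_i(1-x_i)\le\sum_i\mu_i(1-\mu_i)
\le\frac12\sum_kp_k\sum_i(d_{ik}+d_{ik}^2)
\le\frac12\sum_kp_k(x_k+x_k^2).
\]
Averaging over $v^0$ proves~\eqref{eq:pivotal}.
\end{proof}

\subsection{The efficiency guarantee}

Proposition~\ref{prop:pivotal} lets us move part of the charge in~\eqref{eq:gap} from bidders who face uncertain prices to the bidders who cause the uncertainty. After this transfer, each bidder can be treated separately. Set
\[
\delta=0.035,\qquad\gamma=0.2548.
\]

\begin{lemma}[The charge to one bidder]
\label{lem:bidder}
Let $v,b\ge0$ and $a,w\in[0,1]$ satisfy $u:=(v-b)a\ge0$. Let $x:[0,\infty)\to[0,1]$ be measurable, with $(v-t)x(t)\le u$ for all $t$ and $x(t)\le a$ for $t<b$. Then
\begin{equation}
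\int_b^v\min\{x(t),w\}\,\frac{1+5x(t)}6\,dt
+\frac5{12}\int_0^bx(t)\bigl(1+x(t)\bigr)\,dt
\le u+\delta va+\gamma vw.
\label{eq:bidder}
\end{equation}
\end{lemma}

\begin{proof}
Call the left side $C$. If $u=0$, then $x$ vanishes on $[0,v)$. If also $b>v$, then $a=0$ and $x$ vanishes on $[0,b)$. Thus $C=0$ whenever $u=0$. We may therefore assume $a>0$ and $b<v$, and rescale so that $v=1$.

For $0<s\le\xi\le1$, consider the curve $\bar x(t)=\min\{1,s/(1-t)\}$, which reaches $\xi$ at $t=1-s/\xi$. Direct integration gives
\begin{equation}
\int_{1-s/\xi}^1\bar x\,\frac{1+5\bar x}6\,dt
+\frac5{12}\int_0^{1-s/\xi}\bar x(1+\bar x)\,dt=s+\Psi(s,\xi),
\label{eq:curve}
\end{equation}
where
\[
\Psi(s,\xi)=\frac s{12}\bigl(10+3\ln\xi-5\xi-5\ln s-5s\bigr).
\]
Appendix~\ref{app:estimates} verifies this identity and the two estimates
\begin{equation}
\Psi(s,\xi)\le\delta\xi+\gamma,\qquad\Psi(s,1)\le s+\delta.
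\label{eq:estimates}
\end{equation}

Suppose first that $w\ge a$. Take $s=u/w$ and $\xi=a/w$, so that $1-s/\xi=b$. The bound $x(t)\le u/(1-t)$ gives $x\le\bar x$ and $\min\{x,w\}\le w\bar x$ on $[0,1)$. On $[0,b)$ we have $x\le a\le w$, so $x\le w\bar x$ there. Consequently,
\[
C\le w\bigl(s+\Psi(s,\xi)\bigr)\le u+\delta a+\gamma w.
\]

Now suppose that $w<a$. Take $s=1-b=u/a$ and $\xi=1$. The first term of $C$ is at most $ws$. On $[0,b)$ we have $x\le a\bar x\le\bar x$, so the second term is at most $a\Psi(s,1)$. Applying the first estimate in~\eqref{eq:estimates} with weight $w$ and the second with weight $a-w$ gives
\[
C\le ws+w(\delta+\gamma)+(a-w)(s+\delta)=u+\delta a+\gamma w.\qedhere
\]
\end{proof}

The three terms on the right of~\eqref{eq:bidder} are the bidder's utility, a share of her equilibrium welfare, and a share of her contribution to the optimum. Summing them completes the argument.

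\begin{proof}[Proof of Theorem~\ref{thm:guarantee}]
Integrating~\eqref{eq:pivotal} over $t$ and using~\eqref{eq:z} gives
\[
\sum_i\E\int_{b_i}^{v_i}z_i(v_i,t)\bigl(1-x_i(t)\bigr)\,dt
\le\frac12\sum_i\E\int_0^{b_i}x_i(t)\bigl(1+x_i(t)\bigr)\,dt.
\]
Split the integrand in~\eqref{eq:gap} according to $1=\frac16(1+5x_i)+\frac56(1-x_i)$, and apply this inequality to the second part. We obtain
\[
\OPT-\Rev\le\sum_i\E\left[\int_{b_i}^{v_i}z_i(v_i,t)\,\frac{1+5x_i(t)}6\,dt
+\frac5{12}\int_0^{b_i}x_i(t)\bigl(1+x_i(t)\bigr)\,dt\right].
\]
By Lemma~\ref{lem:response}, the hypotheses of Lemma~\ref{lem:bidder} hold almost surely with $a=a_i(b_i)$ and $w=w_i(v_i)$. The bound on $z_i$ in~\eqref{eq:z}, together with~\eqref{eq:opt}, now gives
\[
\OPT-\Rev\le\sum_i\E[u_i]+\delta\,\SW+\gamma\,\OPT.
\]
All terms are finite, and $\Rev+\sum_i\E[u_i]=\SW$. Hence
\[
\SW\ge\frac{1-\gamma}{1+\delta}\,\OPT=\frac{0.7452}{1.035}\,\OPT=0.72\,\OPT.\qedhere
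\]
\end{proof}

\section{The gap between matroids and a single item}
\label{sec:instance}

The guarantee of Theorem~\ref{thm:guarantee} is well below the single-item constant. Most of this difference is unavoidable, even in matching markets. In such a market, each bidder has one value for receiving any item from a publicly known list. The sets of bidders that can be matched to distinct items form a \emph{transversal matroid}.

\begin{theorem}[Inefficient matching markets]
\label{thm:instance}
For every $\varepsilon>0$, there is a transversal matroid with independent values, each supported on at most two points, whose first-price auction has a Bayes--Nash equilibrium of efficiency at most $3/4+\varepsilon$. Ties are broken by a fixed priority order.
\end{theorem}

The market has many local items and several large pools of identical items. A flexible bidder accepts either a local item or an item from one pool, and bids just enough to secure a place in the pool. The seller then assigns her the local item and sells her place to another pool bidder. A specialist who needs the local item is thus replaced by a bidder whose value equals the pool price.

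\subsection{Local items and pools}

Fix an integer $K\ge2$, and let $q=2^{-1/(2K)}$ and $p=1-q$. For $0\le k\le K$, define
\[
y_k=1-q^{2k},\qquad h_k=q^{2(K-k)},
\]
and put $y_{K+1}=\infty$. The prices $y_0,\ldots,y_K$ increase from $0$ to $1/2$, and
\begin{equation}
(1-y_k)h_k=\tfrac12\qquad(0\le k\le K).
\label{eq:indifference}
\end{equation}
Set $\phi_k=y_k/y_{K-1}$ for $1\le k<K$, and $\phi_K=2$. In each case $\phi_k>y_k$.

There are $N$ locations, each with one local item. For each level $k=1,\ldots,K$, there is also a pool of $c=\lceil2pN+N^{2/3}\rceil$ items. We take $N$ large in terms of $K$. Since $p<1/6$, we may assume $c\le N-1$. There are three kinds of bidders.
\begin{itemize}
\item Each location has one \emph{specialist}. She has value $1$ and accepts only the local item.
\item Each location has two \emph{flexible bidders} of each level $k$. They accept the local item and every item of pool $k$. Independently, each is \emph{active} with probability $p$ and then has value $\phi_k$. Otherwise her value is $0$.
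\item Each level $k$ has $c+1$ \emph{pool bidders}. They have value $y_k$ and accept only the items of pool $k$.
\end{itemize}
Thus $h_k$ is the probability that a location has no active bidder of level above $k$. The seller considers all bidders in decreasing order of bids and accepts each one who is not spanned by her predecessors. Ties follow a fixed order that puts the specialists first.

\subsection{An exact equilibrium}

Specialists and inactive flexible bidders bid zero. Pool bidders bid their values. Active flexible bidders randomize slightly above the pool price, because a pool is occasionally oversubscribed.

To define their bids, give each flexible bidder an independent uniform label in $[0,1]$. Fix one flexible bidder of level $k$. Let $\pi_k(\theta)$ be the probability that she is not spanned by the following set: all pool bidders and active bidders of levels above $k$, together with the other active level-$k$ bidders whose labels exceed $\theta$. By symmetry, this probability is the same for all flexible bidders of level $k$.

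Each other level-$k$ flexible bidder belongs to this set independently with probability $p(1-\theta)$. Hence $\pi_k$ is a nondecreasing polynomial on $[0,1]$. If fewer than $c$ of them belong to it, any matching of the set leaves an item of pool $k$ free. Thus $\pi_k(1)=1$, and Chebyshev's inequality gives $\pi_k(0)\to1$ as $N\to\infty$. If all $2N-1$ of them belong to it, they can fill every local item and all of pool $k$, and they span the fixed bidder. Thus $\pi_k(0)<1$, and $\pi_k$ is strictly increasing.

An active level-$k$ bidder with label $\theta$ bids
\begin{equation}
\beta_k(\theta)=\phi_k-(\phi_k-y_k)\frac{\pi_k(0)}{\pi_k(\theta)}.
\label{eq:bids}
\end{equation}
This function is continuous and strictly increasing. It satisfies $\beta_k(0)=y_k$, and $\beta_k(1)\to y_k$ as $N\to\infty$.

\begin{proposition}[Equilibrium]
\label{prop:equilibrium}
For every $K\ge2$ and all sufficiently large $N$, these strategies form a Bayes--Nash equilibrium.
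\end{proposition}

\begin{proof}
Take $N$ large enough that $\beta_k(1)<y_{k+1}$ for every $k$. Bidding zero is optimal for a bidder of value zero. A level-$k$ pool bidder loses with any bid below $y_k$, since the other $c$ pool bidders span her. Bidding her value is therefore optimal.

Consider a specialist. With bid zero, she wins exactly when no flexible bidder at her location is active, so her utility is $h_0=1/2$. With a bid in $[y_l,y_{l+1})$, she loses whenever her location has an active bidder of level above $l$. Indeed, that bidder and the corresponding pool bidders all outbid her and together span her. Her utility is therefore at most $(1-y_l)h_l=1/2$.

Finally, consider an active flexible bidder of level $k$. A bid $\beta_k(\theta)$ with $\theta>0$ almost surely ties with no other bid, and wins with probability $\pi_k(\theta)$. By~\eqref{eq:bids}, it yields utility
\[
U_k=(\phi_k-y_k)\pi_k(0).
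\]
The bid $y_k$ wins with probability at most $\pi_k(0)$, and the bid $\beta_k(1)$ already wins almost surely. No bid of at least $y_k$ can therefore improve on $U_k$.

Suppose instead that she bids in $[y_l,y_{l+1})$ for some $l<k$. She loses if another flexible bidder at her location, of some level $k'>l$, is active. That bidder and the pool bidders of levels $k$ and $k'$ outbid her, and they can fill all items acceptable to them or to her. There are $2(K-l)-1$ such flexible bidders, so she wins with probability at most $h_l/q$. By~\eqref{eq:indifference}, her utility is at most
\[
\frac{(\phi_k-y_l)h_l}{q}=\frac1q\Bigl(\frac12-(1-\phi_k)h_l\Bigr).
\]
For $k<K$, we have $\phi_k\le1$ and $h_l\ge1/2$, so this expression is at most
\[
\frac{\phi_k}{2q}<\frac{\phi_k}{2q^2}=\phi_k(1-y_{K-1})=\phi_k-y_k.
\]
For $k=K$, we have $h_l\le q^2$ and $1/2<q<1$, so it is at most
\[
\frac1{2q}+q<\frac32=\phi_K-y_K.
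\]
These strict inequalities do not involve $N$. Since $U_k\to\phi_k-y_k$, no downward deviation is profitable once $N$ is large.
\end{proof}

\subsection{The welfare loss}

Almost all active flexible bidders are served both in equilibrium and in the efficient allocation. The loss comes from replacing specialists by pool bidders.

\begin{proof}[Proof of Theorem~\ref{thm:instance}]
Fix $K$ and let $N\to\infty$. Let $A_k$ be the number of active level-$k$ bidders, and let $T_k$ be the number of locations whose highest active level is $k$. Then
\[
\E[A_k]=2pN,\qquad\E[T_k]=(h_k-h_{k-1})N=(1-q^2)h_kN.
\]
With probability $1-o(1)$, we have $A_k\le c$ for all $k$. Values are at most $2$ and there are $O(N)$ items, so the complementary event contributes $o(N)$ to each expectation below.

When $A_k\le c$ for all $k$, it is feasible to serve every specialist and every active bidder. Writing $\Phi_K=2p\sum_{k=1}^K\phi_k$, we obtain
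\[
\OPT\ge(1+\Phi_K)N-o(N).
\]

On the same event, every active bidder wins in equilibrium. The bidders with bids of at least $y_k$ have rank $(K-k+1)c+\sum_{l\ge k}T_l$. Thus level $k$ has $c+T_k$ winners, of whom $c+T_k-A_k$ are pool bidders. Exactly $N-\sum_kT_k$ specialists win. Since $c-\E[A_k]=o(N)$,
\[
\frac{\SW}N=1+\Phi_K-\sum_{k=1}^K(1-y_k)(1-q^2)h_k+o(1)
=1+\Phi_K-\frac{K(1-q^2)}2+o(1),
\]
where the last step uses~\eqref{eq:indifference}. Hence
\begin{equation}
\limsup_{N\to\infty}\frac{\SW}{\OPT}\le1-\frac{K(1-q^2)}{2(1+\Phi_K)}.
\label{eq:ratio}
\end{equation}

Now let $K\to\infty$. Both $K(1-q^2)$ and $2pK$ tend to $\ln2$, while $y_{K-1}\to1/2$. Therefore
\[
\Phi_K=4p+\frac{2pK}{y_{K-1}}\cdot\frac1K\sum_{k=1}^{K-1}\bigl(1-2^{-k/K}\bigr)
\longrightarrow2\ln2\int_0^1(1-2^{-s})\,ds=2\ln2-1.
\]
The right side of~\eqref{eq:ratio} tends to $1-\ln2/(4\ln2)=3/4$. Choosing $K$ and then $N$ sufficiently large, and applying Proposition~\ref{prop:equilibrium}, proves the theorem.
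\end{proof}

Two pools already separate matroids from a single item. For $K=2$, we have $\Phi_2=6(1-2^{-1/4})$, and the right side of~\eqref{eq:ratio} is less than $0.851$, whereas $1-1/e^2>0.864$.

\section{Discussion and conclusion}
\label{sec:conclusion}

Independence improves the efficiency of first-price auctions on every matroid, but by less than it does for one item. An uncertain critical bid requires pivotal rivals, and in equilibrium those rivals earn a surplus. With one item, they are also the rivals who take the efficient bidder's place, so their surplus reduces the loss. A matching market can give that place to someone else, and can lose nearly a quarter of the optimal welfare.

The exact price of anarchy in $[0.72,0.75]$ remains open, and we do not claim that either endpoint is tight. Proposition~\ref{prop:pivotal} treats each bid level separately, so inequalities that link several levels may improve the guarantee. It would also be useful to know which classes of matroids retain the single-item constant $1-1/e^2$.

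\begin{thebibliography}{99}
\small

\bibitem{bikhchandani2011}
S.~Bikhchandani, S.~de Vries, J.~Schummer, and R.~V. Vohra.
An ascending Vickrey auction for selling bases of a matroid.
\emph{Operations Research}, 59(2), 2011.

\bibitem{ckst2016}
G.~Christodoulou, A.~Kov\'acs, A.~Sgouritsa, and B.~Tang.
Tight bounds for the price of anarchy of simultaneous first-price auctions.
\emph{ACM Transactions on Economics and Computation}, 4(2), 2016.

\bibitem{efron1981}
B.~Efron and C.~Stein.
The jackknife estimate of variance.
\emph{Annals of Statistics}, 9(3), 1981.

\bibitem{hht2014}
J.~Hartline, D.~Hoy, and S.~Taggart.
Price of anarchy for auction revenue.
In \emph{Proceedings of EC}, 2014.

\bibitem{hsv2026}
J.~Hartline, A.~Shah, and M.~vonAllmen.
Robust analysis of first-price auctions with large supply.
arXiv:2611.10294, 2026.

\bibitem{htw2018}
D.~Hoy, S.~Taggart, and Z.~Wang.
A tighter welfare guarantee for first-price auctions.
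In \emph{Proceedings of STOC}, 2018.

\bibitem{jinlu2023}
Y.~Jin and P.~Lu.
First price auction is $1-1/e^2$ efficient.
\emph{Journal of the ACM}, 70(5), 2023.

\bibitem{kudekar2017}
S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D. Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke.
Reed--Muller codes achieve capacity on erasure channels.
\emph{IEEE Transactions on Information Theory}, 63(7), 2017.

\bibitem{lucier2010}
B.~Lucier and A.~Borodin.
Price of anarchy for greedy auctions.
In \emph{Proceedings of SODA}, 2010.

\bibitem{odonnell2014}
R.~O'Donnell.
\emph{Analysis of Boolean Functions}.
Cambridge University Press, 2014.

\bibitem{short2026}
The price of anarchy for first-price auctions: A short proof of the $1-1/e^2$ lower bound.
arXiv:2612.20236, 2026.

\bibitem{rst2017}
T.~Roughgarden, V.~Syrgkanis, and \'E.~Tardos.
The price of anarchy in auctions.
\emph{Journal of Artificial Intelligence Research}, 59, 2017.

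\bibitem{syrgkanis2014}
V.~Syrgkanis.
\emph{Efficiency of Mechanisms in Complex Markets}.
PhD thesis, Cornell University, 2014.

\bibitem{st2013}
V.~Syrgkanis and \'E.~Tardos.
Composable and efficient mechanisms.
In \emph{Proceedings of STOC}, 2013.

\bibitem{vickrey1961}
W.~Vickrey.
Counterspeculation, auctions, and competitive sealed tenders.
\emph{Journal of Finance}, 16(1), 1961.

\end{thebibliography}

\appendix

\section{Model details and basic bounds}
\label{app:model}

\begin{proof}[Proof of~\eqref{eq:areas}]
Fix nonnegative weights $c_1,\ldots,c_n$, and let $C_t=\{k:c_k>t\}$. An independent set $W$ has weight
\[
\int_0^\infty|W\cap C_t|\,dt\le\int_0^\infty r(C_t)\,dt.
\]
The greedy set contains a basis of every $C_t$, so it attains equality. Apply this to the bids and to the values, and take expectations.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:response}]
Suppose that $i$ bids $b>t$ and is not spanned by $S_t\setminus\{i\}$. Let $W$ be an independent set that omits $i$. If $W\cup\{i\}$ is independent, it has a larger total bid, because $b>0$. Otherwise, the unique circuit in $W\cup\{i\}$ contains a bidder $k\ne i$ outside $S_t$. Exchanging $k$ for $i$ preserves independence and increases the total bid. Thus every maximizing set contains $i$, and $a_i(b)\ge x_i(t)$.

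For $t<b<v_i$, equilibrium gives $u_i\ge(v_i-b)x_i(t)$. Letting $b$ decrease to $t$ proves the second claim for $t<v_i$. For $t\ge v_i$, it follows from $u_i\ge0$.
\end{proof}

\section{Deferred details for the welfare guarantee}

\subsection{The variance bound}
\label{app:variance}

\begin{proof}[Proof of Lemma~\ref{lem:variance}]
Coordinates with $p_k\in\{0,1\}$ are deterministic and can be removed. For the others, put $\sigma_k^2=p_k(1-p_k)$. The functions
\[
\chi_T(S)=\prod_{k\in T}\frac{\one\{k\in S\}-p_k}{\sigma_k}
\]
form an orthonormal basis. Write $g=\sum_T\hat g(T)\chi_T$ and $D_kg(S)=g(S\cup\{k\})-g(S\setminus\{k\})$. Then
\[
\sigma_kD_kg=\sum_{T\ni k}\hat g(T)\chi_{T\setminus\{k\}}.
\]
Since $D_kg$ takes values in $\{-1,0,1\}$, its second moment is $d_k$ and its mean has absolute value at most $d_k$. Thus $\sum_{T\ni k}\hat g(T)^2=\sigma_k^2d_k$ and $\hat g(\{k\})^2\le\sigma_k^2d_k^2$. It follows that
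\[
2\Var(g(S))=2\sum_{T\ne\varnothing}\hat g(T)^2
\le\sum_T|T|\,\hat g(T)^2+\sum_k\hat g(\{k\})^2
\le\sum_k\sigma_k^2(d_k+d_k^2).
\]
Using $\sigma_k^2\le p_k$ completes the proof.
\end{proof}

\subsection{The integral and the two estimates}
\label{app:estimates}

\begin{proof}[Proof of~\eqref{eq:curve}]
Write $b=1-s/\xi$. On $[0,b]$, the integrals of $\bar x$ and $\bar x^2$ are $s\ln(\xi/s)$ and $s(\xi-s)$. On $[b,1-s]$, they are $s\ln(1/\xi)$ and $s(1-\xi)$. On $[1-s,1)$, we have $\bar x=1$. The left side of~\eqref{eq:curve} therefore equals
\[
s+\frac s6\Bigl(\ln\frac1\xi+5(1-\xi)\Bigr)+\frac{5s}{12}\Bigl(\ln\frac\xi s+\xi-s\Bigr)=s+\Psi(s,\xi).\qedhere
\]
\end{proof}

\begin{proof}[Proof of~\eqref{eq:estimates}]
The inequality $\ln y\le y-1$ gives, for every $m>0$,
\[
\ln\xi\le2\xi-1-\ln2,\qquad s\ln\frac1s\le\frac1m+s(\ln m-1).
\]

For the first estimate, take $m=2$. Since $2+2\ln2<3.39$ and $12\delta=0.42$,
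\[
12\bigl(\Psi(s,\xi)-\delta\xi\bigr)\le2.5+3.39s-5s^2+(s-0.42)\xi.
\]
The right side is affine in $\xi\in[s,1]$, so it suffices to check the endpoints:
\begin{align*}
\xi=1:&\qquad2.08+4.39s-5s^2\le2.08+\frac{4.39^2}{20}<3.044,\\
\xi=s:&\qquad2.5+2.97s-4s^2\le2.5+\frac{2.97^2}{16}<3.052.
\end{align*}
Both bounds are below $12\gamma=3.0576$.

For the second estimate, take $m=13$. Since $5\ln13<12.83$,
\[
12\bigl(\Psi(s,1)-s\bigr)=5s\ln\frac1s-7s-5s^2
\le\frac5{13}+0.83s-5s^2
\le\frac5{13}+\frac{0.83^2}{20}<0.42=12\delta.\qedhere
\]
\end{proof}

\end{document}
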